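# The weight-monodromy conjecture implies independence of $l$

Claude

*Autonomous unpublished manuscript*

## §1 The weight complex of a semistable variety

This section states the problem and attaches to a semistable variety a Laplacian whose kernel is controlled by the weight-monodromy conjecture.

Let $K$ be a finite extension of $\mathbf Q_p$ with Weil group $W_K$, and let $X$ be a proper smooth geometrically connected variety over $K$. The letter $l$ always denotes a prime different from $p$. The space $H^i(X_{\bar K},\mathbf Q_l)$ carries a nilpotent monodromy operator $N$ and a filtration by Frobenius weights. We say that **WM($l$) holds for $X$** if $N^a$ maps the part of weight $i+a$ isomorphically onto the part of weight $i-a$, for all $i$ and all $a\ge0$. Deligne's weight-monodromy conjecture says that this is always so.

A second conjecture, due to Serre and Tate [ST], [Se1], says that the traces of $W_K$ on each $H^i$, the local $L$-factor and the conductor are rational and independent of $l$. It is needed to define the Hasse–Weil $L$-function at a bad prime without choosing $l$.

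In equal characteristic both statements are theorems. Terasoma [T] obtained them from Deligne's results [D] by a global argument on a curve over a finite field. Over $K$, WM($l$) is known in dimension at most two [RZ], [dJ], for set-theoretic complete intersections in toric varieties [Sch], and in some other cases. Ochiai [O] and Saito [Sa] proved that the alternating sum of the traces is independent of $l$. Saito separated the individual $H^i$ when the Künneth projectors of $X$ are algebraic.

We prove that **Deligne's conjecture implies the conjecture of Serre and Tate**, with no hypothesis on algebraic cycles (Theorem 3.2). We do not prove Deligne's conjecture itself. The method also shows, unconditionally, that each cohomology group of an arbitrary variety over a number field is a compatible system (Theorem 3.3).

Let $\mathcal X$ be a projective strictly semistable scheme of relative dimension $n\geq 1$ over the integers of a finite extension of $K$, with a very ample line bundle. Let $Y^{(m)}$ be the disjoint union of the $(m+1)$-fold intersections of the components of the geometric special fiber. Throughout, we trivialize $\mathbf Q_l(1)$ and omit Tate twists. Graded by total degree, the $E_1$-term of the weight spectral sequence [RZ], [Sa] is
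$$E^i=\bigoplus_m H^{i-m}(Y^{(m)},\mathbf Q_l)\otimes S_m ,$$
where $S_m$ is the irreducible representation of $\mathfrak{sl}_2$ of dimension $m+1$. It has two commuting actions of $\mathfrak{sl}_2$.

1. The first has the hyperplane class $L$ as raising operator and $\Lambda$ as lowering operator. The operator $[L,\Lambda]$ is $i-n$ on $E^i$.
2. The second acts through the $S_m$, with raising operator $N$ and lowering operator $M$. It preserves the degree $i$.

The differential $d$ is a signed sum of restriction and Gysin maps. It commutes with $L$ and $N$ and raises both $\mathfrak{sl}_2$-weights by one. The cohomology $H^i(E,d)$ is the graded space of $H^i$ of the geometric generic fiber for the weight filtration.

Call a raising operator *Lefschetz* on a graded space if, for all $a\ge 0$, its $a$-th power is an isomorphism from weight $-a$ to weight $a$. The operator $L$ is Lefschetz on $H(E,d)$ by the hard Lefschetz theorem. The operator $N$ is Lefschetz on $H(E,d)$ if and only if WM($l$) holds for the generic fiber.

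As in the Hodge-theoretic setting [GN], put
$$d_L=[\Lambda,d],\qquad d_N=[M,d],\qquad d^*=[\Lambda,d_N]=[M,d_L],\qquad \Delta=dd^*+d^*d .$$
The operators $d,d_L,d_N,d^*$ span a quotient of $S_1\otimes S_1$. The symmetric square of $S_1\otimes S_1$ is the sum of $S_2\otimes S_2$ and a trivial representation, and the anticommutator kills the first summand because $d^2=0$. Hence $\Delta$ commutes with both actions of $\mathfrak{sl}_2$, and
$$d_N^2=0,\qquad dd_N=-d_Nd .$$
Also $\Delta$ commutes with $d$ and is null-homotopic. Let $\mathcal H$ be the generalized kernel of $\Delta$. It is a direct summand of $E$, stable under all these operators, and $H(\mathcal H,d)=H(E,d)$.

The following is the algebraic form of Merkulov's $d\delta$-lemma [M].

**Lemma 1.1.** *Assume WM($l$) for the generic fiber. If $x\in E^i$ and $d_Ndx=0$, then $dx=dd_Ny$ for some $y\in E^{i-1}$.*

*Proof.* Here weights refer to the second $\mathfrak{sl}_2$. The space $E$ is a module over the exterior algebra on $d,d_N$, and $dd_N$ commutes with $\mathfrak{sl}_2$. An $\mathfrak{sl}_2$-stable complement to $\ker dd_N$ generates a free submodule. This submodule is injective, so by complete reducibility it has an $\mathfrak{sl}_2$-stable complementary submodule $E'$.

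The free part is acyclic and satisfies the lemma. On $E'$ we have $dd_N=0$, and $N$ is Lefschetz on $H(E',d)$. It suffices to show that $d=0$ on $E'$.

Put $I=dE'+d_NE'$ and $J=E'\cap\ker d\cap\ker d_N$, so that $I\subset J$. Suppose $d\ne0$, and let $m$ be the largest weight occurring in $I$ or in $E'/J$. All vectors of weight $\pm(m+1)$ lie in $J$.

Suppose $m$ occurs in $I$, and take $v\neq 0$ of weight $-m$ in $I$. Then $v$ is closed and is not a boundary. But $N^mv$ lies in $dE'_{m-1}+d_NE'_{m+1}=dE'_{m-1}$. This contradicts the injectivity of $N^m$ on cohomology.

Otherwise take $v\notin J$ of weight $-m$. Then $d_Nv=0$, so $dv\ne0$. The vector $N^mv$ is closed, and there are no boundaries of weight $m$. By surjectivity on cohomology, $N^mv=N^mv'$ for a closed $v'$ of weight $-m$. Thus $v=v'$, a contradiction. ∎

After an unramified extension, which does not change $E$, we can choose hyperplanes successively transversal to all the $Y^{(m)}$. They cut out strictly semistable schemes $\mathcal X=\mathcal X_n\supset\dots\supset\mathcal X_1$. Let $X_j$ be the generic fiber of $\mathcal X_j$; it has dimension $j$.

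**Proposition 1.2.** *If WM($l$) holds for $X_1,\dots,X_n$, then $d=0$ on $\mathcal H$.*

*Proof.* Suppose not. Let $i$ be the least degree with $d\ne0$ on $\mathcal H^i$, and put $a=n-i$.

*Step 1: $a\ge1$, and $d_L=d^*=0$ on $\mathcal H^i$.* For $j<i$ we have $H^j(E,d)=\mathcal H^j$. Since $L$ is Lefschetz both on $\mathcal H$ and on its cohomology, $\dim H^{2n-j}(E,d)=\dim\mathcal H^{2n-j}$. So no nonzero differential of $\mathcal H$ ends in degree $2n-j$. If $i\ge n$, this applies with $2n-j=i+1$, which is absurd.

Taking $j=i-1$ gives $d=0$ on $\mathcal H^{2n-i}$. The Weyl element of the first $\mathfrak{sl}_2$ conjugates $d$ into $\pm d_L$. Hence $d_L$ and $d^*=[M,d_L]$ vanish on $\mathcal H^i$.

Now define an endomorphism $T$ of $\mathcal H^i$ by
$$L^aT=L^{a-1}d_Nd .$$

*Step 2: $T$ is nilpotent.* It kills $L\mathcal H^{i-2}$, on which $d=0$. Let $x\in\mathcal H^i$ satisfy $\Lambda x=0$. By Step 1 we have $\Lambda dx=0$, and so
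$$\Lambda d_Ndx=d^*dx=\Delta x .$$
Since $\Delta x$ is primitive, $\Lambda L\Delta x=a\Delta x$. Thus $d_Ndx-a^{-1}L\Delta x$ is primitive of degree $n-a+2$, and is killed by $L^{a-1}$. Therefore $T=\Delta/a$ on the primitive part of $\mathcal H^i$, where $\Delta$ is nilpotent.

*Step 3: $\ker T=\ker d$ on $\mathcal H^i$.* Let $r$ be the restriction from $E$ to the corresponding complex of $\mathcal X_{i+1}$. It commutes with $d$, $N$ and $M$. Apply the weak Lefschetz theorem on each $Y^{(m)}$. It shows that $r$ is bijective in degrees $\le i$ and injective in degree $i+1$, and that the Gysin map is injective in degree $i+2$.

The operator $L^{a-1}$ is $r$ followed by the Gysin map. So $Tx=0$ implies $d_Nd(rx)=0$. Lemma 1.1 for $\mathcal X_{i+1}$ then gives $y\in E^{i-1}$ with $dx=dd_Ny$. Projecting to $\mathcal H$, we may take $y\in\mathcal H^{i-1}$. There $d_N=[M,d]$ vanishes, so $dx=0$. The converse inclusion is clear.

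*Step 4.* Suppose $T^2x=0$. By Step 3, $Tx$ is closed. Moreover $L^aTx=-d(L^{a-1}d_Nx)$ is a boundary. Since $L$ is Lefschetz on cohomology and $\mathcal H^i$ contains no nonzero boundary, $Tx=0$. By Step 2 it follows that $T=0$. Step 3 now gives $d=0$ on $\mathcal H^i$, a contradiction. ∎

## §2 Independence of $l$ in characteristic $p$

The operator $\Delta$ involves $\Lambda$, which is not known to be algebraic. This section compares, for different $l$, the numbers obtained from algebraic cycles and $\Lambda$. They are intersection numbers of motivated cycles in the sense of André [A].

Varieties in this section are smooth and projective over $k=\bar{\mathbf F}_p$. Put
$$\mathbf A=\prod_{l\ne p}\mathbf Q_l,\qquad H(W)=\prod_{l\neq p}H^*(W,\mathbf Q_l).$$
An element of $H(W)$ is *algebraic* if it is the class of a single cycle with rational coefficients. By [KM], the Betti numbers are independent of $l$ and the Künneth projectors are algebraic. Moreover, the trace of an algebraic correspondence on each $H^i$ is rational and independent of $l$.

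Let $(W,L)$ be connected and polarized of dimension $m$. Let $i<m$, put $U=H^{2m-i}(W)$, and suppose that its rank $b$ is positive. By Poincaré duality, the isomorphism $L^{m-i}:H^i(W)\to U$ is an algebraic element $f\in U\otimes U$. Antisymmetrizing $f^{\otimes b}$ in each of the two sets of $b$ factors gives an algebraic generator
$$\det f\in \textstyle\bigwedge^bU\otimes\bigwedge^bU\subset H(W^{2b}).$$
Here antisymmetrization is that of ordinary modules. It is algebraic for either parity of $i$, since permutations of the factors act as usual up to their sign.

A *determinant class* is a nonempty external product of such elements. We call a class $u$ *quasi-algebraic* if $u\otimes\sigma$ is algebraic for some determinant class $\sigma$. Quasi-algebraic classes are stable under rational linear combinations, external products and algebraic correspondences. Hence quasi-algebraic correspondences are stable under composition.

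The quasi-algebraic classes on a point form a $\mathbf Q$-subalgebra
$$R\subset\mathbf A .$$
It contains the traces of quasi-algebraic endomorphisms, and therefore the coefficients of their characteristic polynomials.

**Lemma 2.1.** *The inverses of the maps $L^{m-i}:H^i(W)\to H^{2m-i}(W)$, and the operator $\Lambda$, are quasi-algebraic.*

*Proof.* Let $e\in H^i(W)\otimes U$ be the Künneth component of the diagonal. In $f^{\otimes(b-1)}\otimes e\otimes e$, antisymmetrize the two sets of $b$ factors $U$. By Cramer's rule the result is, up to the order of the factors, a nonzero rational multiple of $f^{-1}\otimes\det f$. So $f^{-1}$ is quasi-algebraic.

By the Lefschetz decomposition, $\Lambda$ is a universal rational polynomial in $L$, these inverses and the Künneth projectors. ∎

**Lemma 2.2.** *Let $x\in R$. There exist a connected polarized variety $(X,L)$ of dimension $2r>0$, a smooth connected subvariety $Z$ of dimension $r$, and $\rho\in\mathbf Q^\times$ such that the primitive part $\alpha$ of $[Z]$ satisfies*
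$$\int_X\alpha^2=\rho x^2 .$$

*Proof.* Choose a determinant class $\sigma$ such that $x\sigma$ is algebraic. It lives on a product $W$ of polarized varieties, with the product polarization $L$. Its degree is $\dim W+e$, where $e$ and $\dim W$ are positive and even. Write
$$\sigma=\sum_{j\ge0}L^{e+j}\beta_j\quad(\beta_j\text{ primitive}),\qquad n_j=\int_W L^{e+2j}\beta_j^2 .$$

The $n_j$ are rational and independent of $l$. Indeed, they are isomorphism invariants of the graded cohomology spaces of the factors of $W$, equipped with the Lefschetz operator and the Poincaré pairing. Over $\bar{\mathbf Q}_l$ these structures are classified by the Betti numbers, so they have a common model over $\mathbf Q$.

Some $n_j$ is nonzero. To see this, let $w$ be the Weyl element of $\mathfrak{sl}_2$, which is compatible with tensor products. On each factor it maps $U$ isomorphically onto its dual $H^i$. It therefore maps the line spanned by $\sigma$ onto a dual line, and $\int\sigma\cdot w\sigma\ne0$. This integral is a linear combination of the $n_j$.

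Choose $j$ with $n_j\ne0$, put $s=e+2j$, and let $X=W\times\mathbf P^s$. Let $h$ be the hyperplane class of $\mathbf P^s$. The class $L^j\sigma\otimes1$ has middle degree $2r=\dim X$. Its primitive part is
$$\frac1{s+1}\sum_{\nu=0}^s(-1)^\nu L^{s-\nu}\beta_j\otimes h^\nu ,$$
whose square is $n_j/(s+1)$. So the primitive part of the algebraic class $z=xL^j\sigma\otimes1$ has square $x^2n_j/(s+1)$.

It remains to represent $z$ by a smooth subvariety, which we do by Kleiman's method [K]. From now on $L$ denotes a very ample multiple of the polarization of $X$. Some positive multiple of $z$ is the Chern character of an element of $K_0(X)$. That element can be written as a vector bundle minus copies of a power of $L$. Twisting by a high power of $L$, we obtain a very ample bundle $V$ whose Segre class of degree $r$ is $a z+a'L^r$, with $a\in\mathbf Q^\times$ and $a'\in\mathbf Q$.

Let $v$ be the rank of $V$. By Bertini's theorem, $r+v-1$ general sections of $V$ cut out a smooth connected variety $Z\subset\mathbf P(V)$ of dimension $r$. Its fibers over $X$ are linear spaces. The locus where they have positive dimension has codimension at least $2(r+1)>\dim X$, so it is empty. Thus $Z\to X$ is a closed immersion, with class $az+a'L^r$. Finally, $L^r$ has zero primitive part. ∎

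The next lemma is what links different primes. Discriminants of $l$-adic intersection forms have been studied through Frobenius polynomials in [EJ], and through Lefschetz pencils in [P].

**Lemma 2.3.** *Let $W$ be connected of dimension $2r+1$, with $r\ge1$. Let $Y$ be a smooth member of a very ample linear system containing a Lefschetz pencil. Let $V_l$ be the orthogonal complement of $H^{2r}(W,\mathbf Q_l)$ in $H^{2r}(Y,\mathbf Q_l)$. Then there is $c\in\mathbf Q^\times$ such that*
$$\operatorname{disc}V_l\equiv c \pmod{\mathbf Q_l^{\times2}}\qquad\text{for every } l .$$

*Proof.* The smooth members form a connected family, so we may take $Y$ in the pencil. Suppose the pencil is defined over $\mathbf F_q$, and let $B\subset\mathbf P^1$ parametrize its smooth members.

We use the following facts from [SGA7, XV] and [D, §4], which include the case $p=2$. The space $V_l$ is nondegenerate and has no nonzero invariants under geometric monodromy. The geometric monodromy group is topologically generated by reflections in vanishing cycles $\delta\in V_l$, all of square $\kappa=2(-1)^r$. It follows that these $\delta$ span $V_l$. We give $V_l$ the Galois action for which the pairing is invariant, that is, the twist by $r$.

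Let $\theta$ be the spinor norm, which sends the reflection in $v$ to the square class of $(v,v)$. Put $\nu(g)=0$ or $1$ according as $\det g=1$ or $-1$. The character $g\mapsto\theta(g)\kappa^{\nu(g)}$ of $\pi_1(B)$ has order at most two and is trivial on the geometric fundamental group. It is therefore trivial on the Frobenius element of every closed point of $B\otimes\mathbf F_{q^2}$.

Fix one prime $l$. The product of the reflections in a basis of vanishing cycles has no eigenvalue $1$, since a fixed vector would be orthogonal to the basis. By Chebotarev's theorem, some closed point of $B\otimes\mathbf F_{q^2}$ has a Frobenius element $F$ without eigenvalue $1$.

The characteristic polynomial of $F$ on $V_l$ is the quotient of those on $H^{2r}$ of the fiber and of $W$. It is thus rational and independent of $l$. Zassenhaus's formula [Z] states that
$$\theta(F)=\operatorname{disc}(V_l)\cdot\det\big((1-F)/2\big).$$
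So $c=\kappa^{\nu(F)}\det((1-F)/2)$ works for every $l$. ∎

**Proposition 2.4.** *Let $X,L,Z,\alpha$ be as in Lemma 2.2. There is a nonzero integer $C$ such that, for every sufficiently large integer $t$,*
$$C-\frac1t\int_X\alpha^2\ \in\ \mathbf Q^\times\cdot\mathbf A^{\times2}.$$

*Proof.* Let $W=X\times\mathbf P^1$, and let $h$ be the class of a fiber over $\mathbf P^1$. Regard $Z$ as $Z\times\{0\}$. Let $\widetilde W$ be the blow-up of $W$ along $Z$, with exceptional divisor $P$. Put $D=eL+th$, with $e$ large and fixed and $t$ large.

Both $|D|$ on $W$ and $|D-P|$ on $\widetilde W$ are very ample. We check that they contain Lefschetz pencils. Away from $P$, both systems separate 2-jets at a point and 1-jets at two distinct points. So members having there a non-ordinary singular point, or two singular points, occur in codimension at least two. Members singular at a point of $P$ also occur in codimension at least two, because $\dim P=2r$. A general pencil avoids all of these.

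A general member $Y\in|D|$ containing $Z$ is smooth, since $N^\vee_{Z/W}(D)$ is globally generated of rank $r+1>\dim Z$. Its strict transform $\widetilde Y\in|D-P|$ is the blow-up of $Y$ along $Z$. Let $V$ and $\widetilde V$ be the spaces of Lemma 2.3 for $(W,Y)$ and $(\widetilde W,\widetilde Y)$. Write $[Z]=z_0+z_1$ in $H^{2r}(Y)$, with $z_0\in H^{2r}(W)$ and $z_1\in V$.

We have an orthogonal decomposition $H^{2r}(\widetilde Y)=H^{2r}(Y)\oplus Q$, where $Q\cong\bigoplus_{j=1}^{r-1}H^{2r-2j}(Z)$. The Gysin image of $H^{2r-2}(P\cap\widetilde Y)$ is spanned by $Q$ and $[Z]$. The restriction $H^*(P)\to H^*(P\cap\widetilde Y)$ is onto. Hence the image of $H^{2r}(\widetilde W)$ in $H^{2r}(\widetilde Y)$ is spanned by $H^{2r}(W)$, $Q$ and $[Z]$.

By the weak Lefschetz theorem this image has the rank of $H^{2r}(\widetilde W)$, which is $\operatorname{rank}H^{2r}(W)+\operatorname{rank}Q+1$. So $z_1\ne0$ for each $l$, and $\widetilde V=V\cap z_1^\perp$. Both $V$ and $\widetilde V$ are nondegenerate, and Lemma 2.3 gives
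$$z_1^2=\operatorname{disc}V/\operatorname{disc}\widetilde V\in\mathbf Q^\times\cdot\mathbf A^{\times2}.$$

It remains to compute $z_1^2=[Z]^2-z_0^2$. The number $C=[Z]^2=\deg c_r(N_{Z/Y})$ is the degree of $c(N_{Z/X})/(1+eL)$. It does not depend on $t$, and it is nonzero for large $e$.

Write $z_0=a+hb$ with $a\in H^{2r}(X)$ and $b\in H^{2r-2}(X)$. This class is characterized by $\int_Wz_0vD=\int_Zv$ for all $v\in H^{2r}(W)$. The condition says that $La=0$ and $ta+eLb=[Z]$ on $X$. Thus $a=\alpha/t$, and $z_0^2=\int_Za=t^{-1}\int_X\alpha^2$. ∎

**Proposition 2.5.** *If $x\in R$ is nonzero, then $x_l\ne0$ for a set of primes $l$ of density one. In particular $R$ is an integral domain.*

*Proof.* By Lemma 2.2 and Proposition 2.4, there is $\rho'\in\mathbf Q^\times$ with the following property. For every large integer $t$ there is $c_t\in\mathbf Q^\times$ such that
$$1-\rho'x_l^2/t\equiv c_t\pmod{\mathbf Q_l^{\times2}}\qquad\text{for every }l .$$
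In particular, $c_t$ is a square in $\mathbf Q_l$ whenever $x_l=0$.

Let $l_1$ be a prime with $x_{l_1}\ne0$. Take for $t$ a high power of $l_1$ such that $\rho'x_{l_1}^2/t$ has negative odd valuation. Then $c_t$ has odd valuation at $l_1$. Hence $\mathbf Q(\sqrt{c_t})$ is a quadratic field ramified at $l_1$, in which every $l$ with $x_l=0$ splits.

It follows that $x_l\neq0$ for infinitely many $l$. We may therefore repeat the construction, each time with a prime unramified in the fields already obtained. This gives arbitrarily many linearly disjoint quadratic fields in which all $l$ with $x_l=0$ split. So these primes have density zero. ∎

**Corollary 2.6.** *Let $c,y\in R$ with $c\ne0$, and let $\Pi\in\mathbf Q[T]$ be nonzero. Suppose $\Pi(y_l/c_l)=0$ whenever $c_l\ne0$. Then $y=ac$ for some $a\in\mathbf Q$.*

*Proof.* Let $\Pi_j$ be the homogenized irreducible factors of $\Pi$. Then $c\prod_j\Pi_j(y,c)=0$. Since $R$ is a domain, $\Pi_j(y,c)=0$ for some $j$. This irreducible factor has a root in $\mathbf Q_l$ for a set of primes of density one. By Chebotarev's theorem it is linear. ∎

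## §3 Proof of the main theorem

Let $\mathcal X$ be as in §1. We now regard $E$ as the $\mathbf A$-module formed by the complexes $E_l$ for all $l$. The operators $d,L,N,M$ are matrices of algebraic correspondences between the $Y^{(m)}$. By Lemma 2.1, $\Delta$ is quasi-algebraic.

Let $b$ be the total Betti number of the generic fiber. It is independent of $l$, because the generic fiber has characteristic zero. Since $H(\mathcal H_l,d)=H(E_l,d)$, we have $\dim\mathcal H_l\ge b$, with equality exactly when $d=0$ on $\mathcal H_l$. Hence
$$\det(T-\Delta)=T^b\chi(T),\qquad\chi\in R[T].$$
Put $c=\chi(0)$, and let
$$S(\mathcal X)=\{l: c_l\ne0\}=\{l: d=0\text{ on }\mathcal H_l\}.$$

**Proposition 3.1.**

1. *If WM($l$) holds for $X_1,\dots,X_n$, then $l\in S(\mathcal X)$.*
2. *If $l\in S(\mathcal X)$, then WM($l$) holds for $X_n$.*
3. *The set $S(\mathcal X)$ is empty or has density one.*
4. *Let $\varphi$ be an endomorphism of the complex $E$ given by algebraic correspondences. Its trace on $H^i(E_l,d)$ is rational and independent of $l\in S(\mathcal X)$.*

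*Proof.* Statement (1) is Proposition 1.2, and (3) is Proposition 2.5.

If $l\in S(\mathcal X)$, then $H(E_l,d)=\mathcal H_l$. This space is stable under $N$ and $M$, so $N$ is Lefschetz on it. This proves (2).

For such $l$ we also have $\Delta=0$ on $\mathcal H_l$, and $\chi(\Delta)/c_l$ is the projector onto $\mathcal H_l$. The trace in (4) is therefore $y_l/c_l$, where
$$y=\operatorname{Tr}\big(\chi(\Delta)\varphi\mid E^i\big)\in R .$$
On the other hand, it is a sum of some of the eigenvalues of $\varphi$ on $E_l^i$. By [KM], the characteristic polynomial of $\varphi$ on $E^i_l$ is rational and independent of $l$. So $y_l/c_l$ is a root of a fixed nonzero rational polynomial, and Corollary 2.6 proves (4). ∎

Now let $X$ be a proper smooth geometrically connected variety of dimension $n\ge 1$ over $K$. By de Jong's theorem [dJ], there are a finite normal extension $K'/K$ and a projective strictly semistable scheme $\mathcal X$ over the integers of $K'$ whose generic fiber is an alteration of $X_{K'}$. Let $\delta$ be the degree of this alteration, and choose $X_1,\dots,X_n$ as in §1.

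Let $W_K^+$ be the set of elements of $W_K$ inducing a nonnegative power of the geometric Frobenius. We use the following result of Saito [Sa, Proposition 2.20 and the proof of Theorem 0.1]. For each $\sigma\in W_K^+$ there is an endomorphism $\varphi_\sigma$ of the complex $E$, given by algebraic correspondences independent of $l$, such that
$$\operatorname{Tr}\big(\varphi_\sigma\mid H^i(E_l,d)\big)=\delta\cdot\operatorname{Tr}\big(\sigma\mid H^i(X_{\bar K},\mathbf Q_l)\big)\tag{3.1}$$
for all $i$ and $l$. It is obtained by pulling the diagonal of $X$ back to the product of the alteration and its $\sigma$-conjugate, extending this cycle to the $E_1$-terms, and composing with the map induced by $\sigma$ on the special fiber.

**Theorem 3.2.** *Let $\Sigma$ be the set of primes $l\neq p$ such that WM($l$) holds for $X_1,\dots,X_n$, and assume that $\Sigma$ is not empty. Then there is a set of primes $S\supset\Sigma$, of density one, with the following properties.*

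1. *WM($l$) holds for $X$ for every $l\in S$.*
2. *For all $i$ and all $\sigma\in W_K$, the characteristic polynomial of $\sigma$ on $H^i(X_{\bar K},\mathbf Q_l)$ has rational coefficients independent of $l\in S$.*
3. *The Frobenius-semisimplified Weil–Deligne representation attached to $H^i(X_{\bar K},\mathbf Q_l)$ is independent of $l\in S$. So are the characters of $W_K$ on the graded pieces of the monodromy filtration, the local $L$-factor and the Artin conductor.*

*In particular, suppose the weight-monodromy conjecture holds for smooth projective varieties of dimension at most $n$ over finite extensions of $K$. Then (2) and (3) hold for all $l\ne p$ and all proper smooth varieties of dimension at most $n$ over $K$.*

*Proof.* Take $S=S(\mathcal X)$. By Proposition 3.1 (1) and (3), it contains $\Sigma$ and has density one.

As a representation of an open subgroup of the Galois group, $H^i(X_{\bar K},\mathbf Q_l)$ is a direct summand of $H^i$ of the alteration. So (1) follows from Proposition 3.1 (2).

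By (3.1) and Proposition 3.1 (4), the trace of every element of $W_K^+$ is rational and independent of $l\in S$. Applying this to powers gives (2) for $\sigma\in W_K^+$. Every other element of $W_K$ has its inverse in $W_K^+$, so (2) holds in general.

By (1), the Weil–Deligne representation is pure. A pure Frobenius-semisimple Weil–Deligne representation is determined up to isomorphism by its underlying semisimple representation of $W_K$ [TY, Lemma 1.4], hence by the traces in (2). Thus its isomorphism class over $\mathbf C$ depends neither on $l\in S$ nor on the embedding $\mathbf Q_l\to\mathbf C$. This proves (3).

For the last assertion, $\Sigma$ is the set of all $l\neq p$. A variety that is not geometrically connected is treated by inducing from its components. ∎

At almost all places of a number field no hypothesis is needed. The next theorem answers, in characteristic zero and away from finitely many places, the question of $l$-independence for individual cohomology groups of arbitrary varieties (see the survey [Il]). Its part (3) is conjectured by Serre [Se2, §12]. For abelian varieties, part (3) is due to Kisin and Zhou [KZ].

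**Theorem 3.3.** *Let $F$ be a number field. Each of the following statements holds for all finite places $v$ outside a finite set that does not depend on $l$. In each, $l$ runs over all primes not divisible by $v$, and $\mathrm{Fr}_v$ is a Frobenius element.*

1. *Let $\mathsf M$ be a motive over $F$ in the sense of André [A], and let $a\in\operatorname{End}(\mathsf M)$. For all $m\geq0$, the trace $\operatorname{Tr}(a\circ\mathrm{Fr}_v^m\mid \mathsf M_l)$ is rational and independent of $l$.*
2. *Let $X$ be any separated scheme of finite type over $F$. For each $i$, the characteristic polynomial of $\mathrm{Fr}_v$ on $H^i_c(X_{\bar F},\mathbf Q_l)$ has rational coefficients independent of $l$.*
3. *Let $G$ be the motivic Galois group of $\mathsf M$ for a Betti realization. The class of $\mathrm{Fr}_v$ in the quotient $G/\!/G$ by conjugation is a $\mathbf Q$-point independent of $l$.*

*Proof.* (1) Up to a Tate twist, $\mathsf M$ is a summand of the motive of a smooth projective variety $Y$, and $a$ is a motivated correspondence on $Y$. By definition, $a$ is built from algebraic cycles and the Lefschetz involutions of finitely many polarized varieties. Exclude the places where one of these polarized varieties has bad reduction.

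At any other $v$, Lemma 2.1 shows that the specialization of $a$ is quasi-algebraic. Frobenius is an algebraic correspondence on the reduction of $Y$. So the traces, for varying $l$, form an element of $R$.

The operators $a$ and $\mathrm{Fr}_v$ commute, and each is annihilated by a nonzero rational polynomial independent of $l$. The traces therefore lie in a fixed finite set of algebraic numbers. Apply Corollary 2.6 with $c=1$.

(2) By resolution of singularities and descent, the weight-graded pieces of $H_c^i$ are the homology groups of the realization of a bounded complex of Chow motives over $F$ [GS]. André's category is abelian and semisimple, with exact realizations. So there is a single motive whose $l$-adic realization is $\operatorname{Gr}^WH^i_c$ for every $l$. Apply (1) to it.

(3) The group $G$ is reductive. Its ring of class functions is spanned by the functions $g\mapsto\operatorname{Tr}(ag\mid V)$, where $V$ is a representation over $\mathbf Q$ and $a\in\operatorname{End}_G(V)$. Finitely many of them generate this ring. Apply (1) to the corresponding motives. ∎

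**Remark 3.4.**

1. Let $X$ be a threefold with a projective strictly semistable model over the integers of $K$. Curves and surfaces satisfy WM($l$), so $\Sigma$ is exactly the set of primes for which $X$ itself satisfies WM($l$). In particular, its Weil–Deligne representations agree at any two such primes.
2. For projective $X$ of any dimension, the weak Lefschetz theorem shows that independence of $l$ for $H^i$ follows from the weight-monodromy conjecture in dimension at most $i+1$.
3. When WM($l$) is assumed for one prime only, the argument reaches a set of primes of density one. It does not exclude an exceptional set of density zero.
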